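\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Homeop}{\operatorname{Homeo}_+}
\newcommand{\PSL}{\operatorname{PSL}_2}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Core}{\operatorname{Core}}
\newcommand{\id}{\mathrm{id}}

\title{Surface towers and the classification of hyperbolic-like groups}
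\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group of circle homeomorphisms is hyperbolic-like if all its non-trivial elements have north--south dynamics. We determine the finitely generated groups that act in this way: they are those built from free abelian groups by taking free products and gluing surfaces along arbitrary non-trivial elements. The construction disproves a conjecture of Bonatti. It yields a finitely presented hyperbolic-like group that is not an amalgamated product over an abelian subgroup, and also a simple hyperbolic-like group.
\end{abstract}

\maketitle

\section{Introduction}

A circle homeomorphism is \emph{hyperbolic-like} when it preserves the orientation and its only fixed points are one attractor and one repeller. The same name is given to a non-trivial subgroup of $\Homeop(S^1)$ whose non-trivial elements are all of this kind, and to an abstract group isomorphic to such a subgroup.

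The classical examples are the Fuchsian groups without elliptic or parabolic elements. The convergence group theorem \cite{Tuk,Gab,CJ} recognizes Fuchsian groups by a condition on sequences of elements, and Kova\v{c}evi\'c \cite{Kov2} showed that a condition on single elements cannot do so. She opens gaps in a Fuchsian action and inserts new dynamics there. Carnevale \cite{Car1,Car2} developed this into a general amalgamation procedure, which was expected to account for all examples (see \cite[Conjecture 1.12]{Car1} and \cite{KT}).

\begin{conj}[Bonatti]\label{Conj:B}
Suppose that $G\le\Homeop(S^1)$ acts minimally and that no element other than the identity fixes three points. Then $G$ is semi-conjugate to a subgroup of $\PSL(\RR)$, or it is an amalgamated product over an abelian subgroup.
\end{conj}

A second conjecture arose from the study of quasigeodesic flows \cite{Fra1,Fra2}.

\begin{conj}[Frankel]\label{Conj:F}
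The fundamental group of a closed hyperbolic three-manifold is never hyperbolic-like.
\end{conj}

Hyperbolic-like groups with a global fixed point are subgroups of $\RR$, by work of H\"older, Solodov and Kova\v{c}evi\'c \cite{Kov1}. Bonatti, Carnevale and Triestino \cite{BCT} proved that all the others are locally discrete. Kim and Triestino \cite{KT} then showed that two distinct non-cyclic point stabilizers always play ping-pong, so that they generate their free product.

In this paper we find all finitely generated hyperbolic-like groups. There are more than expected, and some of them contradict Conjecture~\ref{Conj:B}. They are nevertheless very constrained, as the following consequence of the classification shows.

\begin{cor}\label{Cor:main}
Let $G$ be a non-abelian finitely generated hyperbolic-like group. Then $G$ is finitely presented, its first $\ell^2$-Betti number is at least $1$, and it is an amalgamated product or an HNN extension over a cyclic (possibly trivial) subgroup. In particular, Conjecture~\ref{Conj:F} holds.
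\end{cor}

We will see that neither the HNN alternative nor finite generation can be removed from the assertion about splittings. Our classification concerns groups up to isomorphism, and we do not attempt to list their actions. The precise statements are in the next section.

\section{Statement of the main results}

\subsection{Basic notation}

\subsubsection{Pairs and laminations}
A \emph{pair} consists of two distinct points of $S^1$, and we draw it as a chord of the disc. Two pairs are \emph{linked} if their chords cross in the open disc. Given $G\le\Homeop(S^1)$, a pair is \emph{embedded} if it is linked with none of its translates. A \emph{lamination} is a non-empty $G$-invariant closed set of mutually unlinked pairs, called \emph{leaves}. Being linked is an open condition, so the orbit closure of an embedded pair is a lamination. Arcs $(x,y)$ are read counterclockwise.

\subsubsection{Surfaces and towers}\label{Sec:towers}
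A compact connected surface $\Sigma$, orientable or not, is \emph{admissible} if it is a one-holed torus or satisfies $\chi(\Sigma)\le-2$. Among compact surfaces with $\chi<0$, these are exactly the ones that carry an arational measured foliation (see \cite{Pen,Sch}). The group $\pi_1(\Sigma)$ acts by isometries on the $\RR$-tree dual to such a foliation. Arc stabilizers are trivial, and the non-trivial point stabilizers are exactly the conjugates of the boundary subgroups (see \cite{MS91,Gui}).

Let $H_1,\dots,H_k$ be torsion-free groups and let $\Sigma$ be admissible. Identify a generator of each boundary subgroup of $\Sigma$ with a non-trivial element of one of the $H_i$, using every $H_i$ at least once. We say that the fundamental group of this graph of groups is obtained from the $H_i$ by \emph{gluing} $\Sigma$. When $\Sigma$ is closed we take $k=0$.

\begin{defn}
The \emph{surface towers} form the smallest class of groups that contains the finitely generated free abelian groups and is closed under free products and gluing.
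\end{defn}

The name is borrowed from Sela's towers \cite{Sel2}, but here no retraction is required and the gluing elements are arbitrary. For example, $\langle a,b,x\mid[a,b]=x^n\rangle$ is a surface tower for every $n\ge1$. The case $n=2$ shows that the fundamental groups of all closed surfaces with $\chi<0$ are surface towers.

\subsection{Results}

\begin{thmA}[classification]\label{Thm:A}
A non-trivial finitely generated group is hyperbolic-like if and only if it is a surface tower.
\end{thmA}

\begin{thmA}[counterexamples]\label{Thm:B}
\leavevmode
\begin{enumerate}
\item The group
\[
\Gamma=\big\langle x,y,t_1,t_2,t_3\ \big|\ [x,y]=1,\ \ x\cdot t_1xt_1^{-1}\cdot t_2yt_2^{-1}\cdot t_3yt_3^{-1}=1\big\rangle
\]
is hyperbolic-like, and it is not a non-trivial amalgamated product over an abelian subgroup.
\item Every countable hyperbolic-like group embeds in a countable simple hyperbolic-like group. The latter is neither a non-trivial amalgamated product over an abelian subgroup nor an HNN extension.
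\end{enumerate}
The groups in (1) and the simple groups in (2) have faithful actions that contradict Conjecture~\ref{Conj:B}.
\end{thmA}

All our examples come from the following criterion.

\begin{thmA}[combination]\label{Thm:C}
Let $G$ be a non-trivial countable group acting by isometries on an $\RR$-tree with trivial arc stabilizers. If every non-trivial point stabilizer is hyperbolic-like, then so is $G$.
\end{thmA}

The same construction shows that the non-geometric ping-pong partitions of \cite[Theorem B]{KT} do occur, which was left open there; see Proposition~\ref{Prop:nongeom}.

\subsection{Overall strategy}
To prove Theorem~\ref{Thm:C} we make the tree planar and let $G$ act on the circle around it. Planar trees are a known source of circular orders \cite{CD,BS}. The point here is that trivial arc stabilizers allow any choice of planar structure at the branch points to be made equivariantly, while keeping exactly two fixed points. Theorem~\ref{Thm:B} follows by gluing four-holed spheres.

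For the converse, we first find an embedded pair by studying pointwise limits of group elements (Section~\ref{Sec:pairs}). Unless $G$ is a surface group, the pair can be chosen away from the fixed points of hyperbolic-like elements. This step uses the ping-pong theorem of Kim and Triestino. The resulting lamination carries an invariant measure, in the spirit of \cite{Sac,Lev}, and is dual to an $\RR$-tree with trivial arc stabilizers (Section~\ref{Sec:trees}). Rips theory then exhibits the top floor of the tower, and the first $\ell^2$-Betti number bounds the number of floors (Section~\ref{Sec:end}).

\section{Basic dynamics of hyperbolic-like groups}

\subsection{Point stabilizers}
We use the following facts; see \cite[Section 3]{KT}. In a hyperbolic-like group, two non-trivial elements commute if and only if they share a fixed point, and then they share both. Point stabilizers embed in $\RR$. No element exchanges two points, since it would have no fixed point. Thus the maximal abelian subgroups are the non-trivial point stabilizers, and they are malnormal. A non-cyclic point stabilizer has a unique minimal closed invariant set in each of the two open arcs bounded by its fixed points. This set is perfect and lies in the closure of every orbit in that arc.

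\begin{thm}[{Kim--Triestino \cite[Theorem B]{KT}}]\label{Thm:KT}
Let $G$ be hyperbolic-like, and let $p$ and $q$ be points of the same orbit whose stabilizers $H$ and $K$ are non-cyclic and distinct. Suppose that the pairs fixed by $H$ and $K$ are unlinked. Then these pairs lie in disjoint open arcs $U_p$ and $U_q$, respectively, such that $(H\setminus\{\id\})(U_q)\subset U_p$ and $(K\setminus\{\id\})(U_p)\subset U_q$.
\end{thm}

\subsection{Minimal models}
Passing to a minimal action may merge the two fixed points of an element, so we enlarge the class slightly. Call $G\le\Homeop(S^1)$ \emph{weakly hyperbolic-like} if each non-trivial element is hyperbolic-like or has a single fixed point, and if elements with a common fixed point commute. Commuting non-trivial elements then have the same fixed points. A point is \emph{hyperbolic} if it is fixed by a hyperbolic-like element of $G$, and its \emph{axis} is the pair fixed by that element.

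Suppose that such a group $G$ is non-abelian. It preserves no probability measure, because the support of that measure would be fixed by every element. So $G$ has a unique minimal set $\Lambda$, which is the circle or a Cantor set \cite{Ghy}. Collapse the closure of each component of $S^1\setminus\Lambda$ to a point. A fibre is preserved by $g\neq\id$ exactly when it contains a fixed point of $g$, and two elements preserving the same fibre both fix its endpoints. The action on the quotient circle is therefore faithful, minimal and weakly hyperbolic-like. We call it the \emph{minimal model} of $G$.

\begin{lem}\label{Lem:model}
Let $G$ be non-abelian, weakly hyperbolic-like and minimal.
\begin{enumerate}
\item No sequence in $G\setminus\{\id\}$ converges uniformly to the identity on a non-empty open arc.
\item For any non-empty open arcs $I$ and $J$, there is $g\in G$ with $g(S^1\setminus I)\subset J$.
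\item If $G$ is finitely generated, every non-empty closed invariant set of pairs, ordered or not, contains a minimal one.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Lemma 4.6]{BCT}, in the form recalled in \cite[Section 3.2]{KT}, a group with no invariant probability measure and a uniform bound on the number of fixed points is locally discrete, unless it has an element without fixed points. This gives (1).

By minimality, some $h\neq\id$ has its repelling or unique fixed point in $I$. Its large powers send $S^1\setminus I$ close to a single point, which some element moves into $J$. This gives (2).

For (3), let the circle have length $1$ and fix a finite symmetric generating set. Take $\varepsilon<1/2$ such that the generators send arcs shorter than $\varepsilon$ to arcs shorter than $1/2$. If all translates of a pair had diameter less than $\varepsilon$, its short arc would always be sent to the short arc of the image, contradicting (2). So every orbit meets the compact set of pairs of diameter at least $\varepsilon$, and Zorn's lemma applies.
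\end{proof}

\begin{lem}\label{Lem:isolated}
Let $\cL$ be a lamination of a weakly hyperbolic-like group, and let $\ell=\{a,z\}$ be a leaf with $a$ hyperbolic. Then the axis of $a$ is a leaf, and all leaves close enough to this axis share an endpoint with it. If $\ell$ is not the axis, all leaves close enough to $\ell$ have $a$ as an endpoint.
\end{lem}

\begin{proof}
Let $a$ be the repeller of $g$. The leaves $g^n\ell$ converge to the axis. A pair close to the axis and disjoint from it is linked either with the axis or with its own image under $g$. If $\ell$ is not the axis, a pair close to $\ell$ and not containing $a$ is linked either with the axis or with $g^{-1}\ell$.
\end{proof}

\section{From trees to circles}

\subsection{Hyperbolic-like orders}

\begin{defn}
A \emph{hyperbolic-like order} for $G$ is a countable circularly ordered set $\Omega$, with a free order-preserving action of $G$, satisfying the following. For each $g\neq\id$, the set $\Omega$ is the disjoint union of two non-empty $g$-invariant intervals $R(g)$ and $L(g)$ such that, in their linear orders and for all large $n$,
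\[
g^n\omega>\omega'\quad\text{if }\omega,\omega'\in R(g),\qquad\qquad g^n\omega<\omega'\quad\text{if }\omega,\omega'\in L(g).
\]
\end{defn}

\begin{lem}\label{Lem:order}
A non-trivial countable group is hyperbolic-like if and only if it has a hyperbolic-like order. Every such order embeds equivariantly in the circle of a hyperbolic-like action.
\end{lem}

\begin{proof}
Given an action, take a countable dense invariant set of points with trivial stabilizer. Conversely, given $\Omega$, order $\Omega\times\QQ$ lexicographically. This circular order is countable and dense, hence isomorphic to $\QQ/\ZZ$, and the action extends to the circle. The sets $R(g)\times\QQ$ and $L(g)\times\QQ$ are dense in two complementary arcs. The element $g$ has no fixed point inside these arcs and moves them in opposite directions.
\end{proof}

We prove Theorem~\ref{Thm:C} in a form that can be iterated.

\begin{prop}\label{Prop:combine}
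Let $G$ act on an $\RR$-tree $T$ as in Theorem~\ref{Thm:C}. Then $G$ has a hyperbolic-like order. It can be chosen to contain, equivariantly, any given hyperbolic-like order for the stabilizer of a point $x_0\in T$.
\end{prop}

\begin{proof}
Each non-trivial elliptic element has a unique fixed point. Take a countable invariant set $X\subset T$ that contains $x_0$ and all these fixed points, meets the translation line of every loxodromic element, and is closed under taking medians. For $x\in X$, let $D_x$ be the set of directions at $x$ that meet $X$. An element fixing a direction fixes an arc, so the stabilizer $G_x$ acts freely on $D_x$. For one point $x$ in each orbit, choose:
\begin{itemize}
\item an oriented circle $C_x$ with an action of $G_x$, hyperbolic-like if $G_x$ is non-trivial;
\item an equivariant injection $\iota_x\colon D_x\to C_x$;
\item a countable dense invariant set $\Omega_x\subset C_x\setminus\iota_x(D_x)$ of points with trivial stabilizer.
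\end{itemize}
This is possible because only countably many points of $C_x$ have non-trivial stabilizer. By Lemma~\ref{Lem:order}, we may arrange that $\Omega_{x_0}$ contains the given order. Transport these data by $G$ and set $\Omega=\bigsqcup_{x\in X}\Omega_x$. The action on $\Omega$ is free.

Think of an element of $\Omega_x$ as a short hair attached to $T$ at $x$. Finitely many hairs span a finite tree whose branch points lie in $X$, and $C_x$ orders the edges at $x$ cyclically. This tree is therefore planar, and its hairs inherit a circular order. The orientation of three hairs is read in $C_x$, where $x$ is the median of their base points. So these finite orders are compatible and define an invariant circular order on $\Omega$. Define $\pi_x\colon\Omega\to C_x$ to be the inclusion on $\Omega_x$, and to send a hair based elsewhere to $\iota_x(d)$, where $d$ is the direction containing it. By construction, $\pi_x$ is monotone.

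Let $g\neq\id$ fix a point $x$. Its two fixed points in $C_x$ are not in the image of $\pi_x$. The preimages of the two open arcs that they bound are the required intervals $R(g)$ and $L(g)$.

Now let $g$ be loxodromic, with translation line $A$. The base point $u$ of a hair $\omega$ projects to $A$ at the median $x$ of $g^{-1}u$, $u$ and $gu$, and $x\in X$. The two directions of $A$ at $x$ cut $C_x$ into a right and a left arc, one of which contains $\pi_x(\omega)$. Let $R(g)$ and $L(g)$ consist of the hairs on the right and on the left of $A$. They are non-empty, as $\Omega_x$ is dense. By planarity they are intervals, and the projection to $A$ is non-decreasing on the first and non-increasing on the second. Since $g$ translates $A$, the required inequalities hold.
\end{proof}

\subsection{First applications}

\begin{cor}\label{Cor:glue}
A group obtained from countable hyperbolic-like groups by a free product, or by gluing an admissible surface, is hyperbolic-like. One may also glue countably many surfaces to one group at once. In particular, non-trivial surface towers are hyperbolic-like.
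\end{cor}

\begin{proof}
For free products, use the Bass--Serre tree. For a gluing, start from the Bass--Serre tree of the graph of groups. Replace each surface vertex by the $\RR$-tree dual to an arational foliation, attach each incident edge at the point fixed by its stabilizer, and collapse these edges. Every non-degenerate arc of the resulting $\RR$-tree has a non-degenerate subarc in one of the dual trees, and two dual trees share at most one point. Thus arc stabilizers are trivial. The non-trivial point stabilizers are the conjugates of the given groups, so Proposition~\ref{Prop:combine} applies. Finally, $\ZZ^n$ embeds in the group of positive homotheties of $\RR\mathrm P^1$.
\end{proof}

In \cite{KT}, two non-cyclic stabilizers fixing unlinked pairs are in the \emph{geometric case} when there are arcs $U_p$ and $U_q$ as in Theorem~\ref{Thm:KT}.

\begin{prop}\label{Prop:nongeom}
The group $\ZZ^2*\ZZ^2$ has a hyperbolic-like action in which the two factors fix unlinked pairs and are not in the geometric case.
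\end{prop}

\begin{proof}
Call the factors $H$ and $K$. In the Bass--Serre tree, replace the vertex of $K$ by a line on which $K$ acts freely by translations, and attach the edges along an orbit. Do this equivariantly and collapse the edges. At the point $x$ fixed by $H$, the directions are the $H$-translates of the two directions $d_\pm$ of the line of $K$.

Run the construction above with $H$ acting on $C_x=\RR\mathrm P^1$ by homotheties, and with $\iota_x(d_\pm)$ positive and in different orbits. Let $p$ be a fixed point of $H$ in the resulting action. The fixed points $q$ and $\overline q$ of $K$ are limits of hairs in the directions $d_+$ and $d_-$, so the two fixed pairs are unlinked. Some $h\in H$ sends $\iota_x(d_+)$ strictly between $\iota_x(d_+)$ and $\iota_x(d_-)$. Then $hq$ lies in the arc from $q$ to $\overline q$ that avoids $p$. In the geometric case this arc would lie in $U_q$, whereas $hq\in U_p$.
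\end{proof}

\section{Counterexamples to Bonatti's conjecture}

\begin{proof}[Proof of Theorem~\ref{Thm:B}(1)]
The group $\Gamma$ is obtained from $H=\langle x,y\rangle\cong\ZZ^2$ by gluing a four-holed sphere along $(c_0,c_1,c_2,c_3)=(x,x,y,y)$. So it is hyperbolic-like. With $t_0=\id$, the boundary elements of the surface group $F$ are $\gamma_i=t_ic_it_i^{-1}$. In the action on the $\RR$-tree of Corollary~\ref{Cor:glue}, non-trivial elements of $H$ fix a single point, whose stabilizer is $H$. Hence $H$ is maximal abelian.

Suppose that $\Gamma$ is a non-trivial amalgamated product over an abelian subgroup, and let $T$ be its Bass--Serre tree. There are two orbits of vertices, and each vertex stabilizer is transitive on the incident edges. Let $M$ be a maximal abelian subgroup. We have:
\begin{itemize}
\item[$(*)$] If two edges $e$ and $e'$ at a vertex $u$ are each fixed by a non-trivial element of $M$, then some element of $M$ fixes $u$ and sends $e$ to $e'$.
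\end{itemize}
Indeed, both edge stabilizers are abelian, so they lie in $M$. An element of $\Stab(u)$ sending $e$ to $e'$ conjugates one onto the other, and belongs to $M$ by malnormality.

If $H$ fixed no vertex, it would act by translations on a line with non-trivial kernel, contradicting $(*)$. So $H$ fixes a vertex $v$. By $(*)$ again, every vertex fixed by a non-trivial element of $H$ is at distance at most $1$ from $v$.

Suppose first that $F$ fixes a vertex $w$. As $\gamma_i$ fixes $w$, each $t_iv$ is equal or adjacent to $w$. If $w$ is in the orbit of $v$, then $t_iv=v$ for all $i$ and $\Gamma$ fixes $v$, which is absurd. Otherwise $c_i$ fixes the edge $e_i=[v,t_i^{-1}w]$. By $(*)$ these edges lie in one $H$-orbit, so they have the same stabilizer in $H$. This stabilizer contains every $c_i$, so it equals $H$. Hence the $e_i$ coincide, and $\Gamma$ fixes $w$, which is again absurd.

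Suppose now that $F$ fixes no vertex. Its boundary elements are elliptic and its edge stabilizers are cyclic, so its minimal subtree is dual to a family of disjoint non-peripheral simple closed curves \cite[Theorem III.2.6]{MS84}. On a four-holed sphere these are parallel to a single curve $\delta$. The groups of the two pairs of pants bounded by $\delta$ fix distinct vertices $w_1$ and $w_2$, and $\delta$ fixes $[w_1,w_2]$.

In the Bass--Serre tree of the gluing, a non-trivial power of $\delta$ fixes only the vertex of $F$. So it is not conjugate into $H$, and $\langle\delta\rangle$ is maximal abelian in $\Gamma$. The edge stabilizers of $T$ are thus conjugate into $\langle\delta\rangle$, and non-trivial elements of $H$ fix no edge of $T$. Each $w_j$ is fixed by a conjugate of some $c_i$, so both lie in the orbit of $v$. Then $[w_1,w_2]$ contains two adjacent edges, both fixed by $\langle\delta\rangle$. This contradicts $(*)$.
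\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}(2)]
Let $G_0$ be the given group, with a hyperbolic-like order $\Omega_0$. To obtain $G_{n+1}$ from $G_n$, glue one four-holed sphere along $(h^{-1},g,g,g)$ for each pair $(g,h)$ of non-trivial elements of $G_n$. By Proposition~\ref{Prop:combine} and the proof of Corollary~\ref{Cor:glue}, the group $G_{n+1}$ has a hyperbolic-like order $\Omega_{n+1}\supset\Omega_n$.

A point $\omega$ lies in $R(g)$ exactly when $(g^{-1}\omega,\omega,g\omega)$ is positively oriented. So the partitions of the $\Omega_n$ are compatible, and $\bigcup_n\Omega_n$ is a hyperbolic-like order for $G_\infty=\bigcup_nG_n$. In $G_\infty$, any non-trivial element is a product of three conjugates of any other. Hence $G_\infty$ is simple, and it is not an HNN extension.

Suppose that $G_\infty=A*_CB$ with $C$ abelian and $A\ne C\ne B$. Since $C$ lies in a proper malnormal subgroup, it meets one of its conjugates trivially. By \cite[Corollary 2.2]{MO}, such an amalgam is virtually cyclic or acylindrically hyperbolic. Acylindrically hyperbolic groups are SQ-universal \cite{DGO}, so neither case is compatible with simplicity.
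\end{proof}

To finish the proof of Theorem~\ref{Thm:B}, consider the minimal model of $\Gamma$ or of $G_\infty$. Non-trivial elements have at most two fixed points. By minimality, a semi-conjugacy to a subgroup of $\PSL(\RR)$ would be a conjugacy, and the subgroup would be discrete by Lemma~\ref{Lem:model}(1). But a torsion-free Fuchsian group is free or a closed surface group, so it does not contain $\ZZ^2$ and is not simple.

\section{Existence of embedded pairs}\label{Sec:pairs}

Throughout this section, $G$ is finitely generated, non-abelian, weakly hyperbolic-like and minimal.

\begin{thm}\label{Thm:pair}
The group $G$ has an embedded pair.
\end{thm}

\subsection{Staircases}
Let $E$ be the closure of $G$ among all maps $S^1\to S^1$, for pointwise convergence. This is the enveloping semigroup \cite{Ell}. It is a compact semigroup in which $\chi\mapsto\chi\psi$ is continuous for every $\psi$. Its elements lift to non-decreasing maps of $\RR$ commuting with the unit translation. By Helly's theorem, $E$ is sequentially compact and each of its elements is the limit of a sequence in $G$.

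A \emph{flat} of $\psi\in E$ is a maximal open arc on which $\psi$ is constant. We call $\psi$ a \emph{staircase} if it has two flats with distinct values, and we call the ordered pair of these values a \emph{value pair} of $\psi$. An element of $E$ \emph{separates} a pair if it is injective on it.

Given $\psi=\lim g_n$, we pass to a subsequence along which $g_n^{-1}$ converges, and write $\psi^*$ for the limit. Once completed by vertical segments at the jumps, the graphs of $\psi$ and $\psi^*$ are mirror images of each other. Consequently:
\begin{itemize}
\item[(a)] $\psi^*$ is locally constant outside the closure of $\psi(S^1)$;
\item[(b)] the image of $\psi^*$ meets each flat of $\psi$ in at most one point;
\item[(c)] $\psi^*$ separates every pair linked with a value pair of $\psi$.
\end{itemize}

\begin{lem}\label{Lem:two}
No element of $E$ has two fixed points at which it is locally constant.
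\end{lem}

\begin{proof}
Otherwise, some element of $G$ would send each of two disjoint closed arcs into its own interior. It would be non-trivial, with a fixed point in each of these arcs and in each complementary arc.
\end{proof}

Recall that $G$ is a \emph{convergence group} if every sequence of distinct elements has a subsequence converging to a constant, locally uniformly outside one point.

\begin{lem}\label{Lem:stair}
If $G$ is not a convergence group, then $E$ contains a staircase.
\end{lem}

\begin{proof}
There are distinct elements $g_n\to\psi$ such that the completed graph of $\psi$ is not the union of a horizontal and a vertical circle. If this graph has horizontal segments at two heights, then $\psi$ is a staircase. If it has vertical segments at two places, then $\psi^*$ is a staircase. Otherwise $\psi$ is continuous and injective on some open arc. Then $g_{n+1}^{-1}g_n$ converges uniformly to the identity on a smaller arc, contradicting Lemma~\ref{Lem:model}(1).
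\end{proof}

\subsection{Reduced staircases}
Let $\psi$ be a staircase with value pair $m$. We say that $(\psi,m)$ is \emph{reduced} if, for every $\chi\in E$ separating $m$, there is $\theta\in E$ with $\theta\chi\psi=\psi$. In this case $(\chi\psi,\chi(m))$ is reduced for every such $\chi$. Moreover $\theta\chi$ is the identity on $\psi(S^1)$, so Lemma~\ref{Lem:two} gives:
\begin{equation}\label{Eq:one}
\text{if $\chi$ separates $m$, then $\chi$ is locally constant at no more than one point of $\psi(S^1)$.}
\end{equation}

\begin{lem}\label{Lem:reduced}
Let $\psi_0$ be a staircase. There is a minimal set $\cM$ of ordered pairs such that every $m\in\cM$ belongs to a reduced pair $(\psi,m)$ with $\psi\in E\psi_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{Lem:model}(3), the orbit closure of a value pair of $\psi_0$ contains a minimal set $\cM$. Let $m\in\cM$. By compactness of $E$, some $\psi_1\in E\psi_0$ has value pair $m$. The elements of $E$ fixing both points of $m$ form a compact semigroup $S$. By Zorn's lemma, choose $u\in S$ with $Su$ minimal among the compact sets of this form, and put $\psi=u\psi_1$.

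If $\chi$ separates $m$, then $\chi(m)\in\cM$, and minimality of $\cM$ gives $\theta_1\in E$ with $\theta_1\chi\in S$. As $S\theta_1\chi u=Su$ contains $u$, there is $\theta_2\in S$ with $\theta_2\theta_1\chi u=u$. Thus $(\psi,m)$ is reduced.
\end{proof}

\begin{lem}\label{Lem:connected}
Suppose that no pair is embedded. Then any two pairs in an invariant set $\cM$ are joined by a chain in $\cM$ whose consecutive terms are linked.
\end{lem}

\begin{proof}
Let $\cN\subset\cM$ be a class for this relation, and let $C$ be the closure of the set of its endpoints. Each pair in $\cN$ is linked with another one. If a pair $\ell$ is linked with no pair in $\cN$, then $C$ lies in one of the two closed arcs bounded by $\ell$. Indeed, each pair in $\cN$ lies in exactly one of these arcs, and linked pairs lie in the same one.

Suppose that $C\ne S^1$, and let $\ell$ bound a component of $S^1\setminus C$. If $h\cN=\cN$, then $h\ell$ and $\ell$ are unlinked. If $h\cN\ne\cN$, the observation above shows that no pair in $h\cN$ is linked with $\ell$. Applied again, it shows that $hC$ lies on one side of $\ell$. So $\ell$ is embedded, contrary to the hypothesis. Hence $C=S^1$, every pair is linked with one in $\cN$, and $\cN=\cM$.
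\end{proof}

\subsection{Proof of Theorem~\ref{Thm:pair}}
A convergence group is conjugate to a Fuchsian group \cite{Tuk,Gab,CJ}. In our case the quotient is then a hyperbolic surface of finite area. It contains a simple complete geodesic, whose lifts are embedded pairs. By Lemma~\ref{Lem:stair}, we may therefore assume that $E$ contains a staircase. We suppose that no pair is embedded, and seek a contradiction.

\smallskip
\emph{Case 1: every staircase has infinite image.}
Take $\cM$ as in Lemma~\ref{Lem:reduced}. For a reduced $(\psi,m)$ with $m\in\cM$, let $D(\psi)\ne\varnothing$ be the set of accumulation points of $\psi(S^1)$. Let $(\psi',m')$ be another one, with $m'$ linked with $m$. By (c), the map $\psi^*$ separates $m'$. By (a) and \eqref{Eq:one}, all points of $\psi'(S^1)$ but at most one lie in the closure of $\psi(S^1)$. So $D(\psi')\subset D(\psi)$, and equality holds by symmetry.

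By Lemma~\ref{Lem:connected}, the closed set $D=D(\psi)$ does not depend on $(\psi,m)$. It is therefore invariant, and equals $S^1$. But $(\psi^*\psi',\psi^*(m'))$ is also reduced, with value pair in $\cM$. By (b), $D(\psi^*\psi')$ misses the flats of $\psi$, a contradiction.

\smallskip
\emph{Case 2: some staircase has finite image.}
Let $r\ge2$ be the least number of flats of such a staircase. By Lemma~\ref{Lem:reduced}, there is a reduced one $\psi=\lim g_n$ with $r$ flats. Let $Y$ be the set of its values on the flats, and let $U_y$ be the flat with value $y$. Write $y^-$ and $y^+$ for the predecessor and successor of $y$ in $Y$, and call the arcs $(y,y^+)$ the \emph{gaps} of $Y$. The map $\chi=\psi^*$ sends $(y,y^+)$ to the common endpoint of $U_y$ and $U_{y^+}$, and sends $y$ into $\overline{U_y}$. By the choice of $r$, every element of $E$ is injective or constant on $Y$.

We will show, for every $y\in Y$, that
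\begin{equation}\label{Eq:ends}
\chi(y)\text{ is not the right endpoint of }U_y,\quad\text{and}\quad\chi(y^+)\text{ is not the left endpoint of }U_{y^+}.
\end{equation}
It follows that $\chi(y)\in U_y$ for every $y$. Then $\chi\psi$ fixes the $r$ points $\chi(y)$ and is locally constant at them, contradicting Lemma~\ref{Lem:two}.

Choose $h\in G$ such that $\{y,y^+\}$ is linked with its image under $h$. Replacing $h$ by $h^{-1}$ if needed, the points $hy$, $y$, $hy^+$, $y^+$ are in counterclockwise order. The maps $\chi h$ and $\chi h^{-1}$ are not constant on $Y$, so they are injective on it. Since $\chi$ is locally constant outside $Y$, \eqref{Eq:one} shows that each of $hY\setminus Y$ and $Y\setminus hY$ has at most one point. Now $hy^+\notin Y$ and $y\notin hY$. It follows that $r\ge3$, and that
\[
hY=(Y\setminus\{y\})\cup\{hy^+\},\qquad hy=y^-,\qquad hy^{++}=y^+.
\]

Pass to a subsequence along which $\chi hg_n$ converges to some $\omega\in E$. This map has finite image. For $x$ outside a countable set, no $hg_n(x)$ lies in $Y$, so $\omega(x)$ is the value of $\chi$ on some gap. On $U_{y^+}$ this gap is $(y,y^+)$. On $U_y$ it is a gap adjacent to $y^-$, which is a different one as $r\ge3$. So $\omega$ is a staircase, and by the choice of $r$ all $r$ gaps occur.

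In particular, there are $z\in Y$ and $x\in U_z$ with $hg_n(x)\in(y^-,y)$ for large $n$. The limit $hz$ lies in $[y^-,y]\cap hY=\{hy\}$. Thus $z=y$, and $g_n(x)$ converges to $y$ from the right. So $g_n^{-1}(y)$ lies to the left of the point $x\in U_y$, which proves the first half of \eqref{Eq:ends}.

The second half is symmetric. A limit of $\chi h^{-1}g_n$ must use the gap $(y^+,y^{++})$, whose closure meets $h^{-1}Y$ only at $y^{++}=h^{-1}y^+$. So $g_n(x)$ converges to $y^+$ from the left for some $x\in U_{y^+}$. \qed

\section{From circles to trees}\label{Sec:trees}

\subsection{Avoiding hyperbolic points}

\begin{prop}\label{Prop:free}
Let $G$ be a non-abelian finitely generated hyperbolic-like group. Either its minimal model has an embedded pair with no hyperbolic endpoint, or $G$ is the fundamental group of a surface.
\end{prop}

\begin{proof}
We work in the minimal model and assume that every embedded pair has a hyperbolic endpoint.

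\begin{claim}
A hyperbolic endpoint of an embedded pair has cyclic stabilizer.
\end{claim}

Suppose that its stabilizer $H$ is not cyclic. Its axis is embedded, by Lemma~\ref{Lem:isolated}. Return for a moment to the original action. Let $p$ be a fixed point of $H$, and let $\Core(p)$ be the union of the minimal sets of $H$ on the two sides of its axis. Both sides meet $\Lambda$, so $\Core(p)\subset\Lambda$.

For $h\notin H$, apply Theorem~\ref{Thm:KT} to $p$ and $q=hp$. The arc $U_q$ is disjoint from its images under $H\setminus\{\id\}$, so it misses $\Core(p)$. On the other hand, $\Core(q)\subset\overline{U_q}$. Indeed, one side of the axis of $q$ is contained in $U_q$. On the other side, the minimal set is accumulated by the $\Stab(q)$-orbit of $p$, which lies in $U_q\cup\{p\}$. So no pair in $\Core(p)$ is linked with a pair in $h\Core(p)$.

Choose a pair in $\Core(p)$ with one point on each side of the axis. It is also unlinked with its $H$-translates, so it is embedded. Minimal sets of $H$ are uncountable, so we can choose both points to project to non-hyperbolic points of the minimal model. This contradicts our assumption.

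\begin{claim}
Both endpoints of an embedded pair are hyperbolic.
\end{claim}

Suppose that $\{a,z\}$ is embedded, with $a$ hyperbolic and $z$ not, and let $g$ generate $\Stab(a)$. We show that $\ell=\{z,gz\}$ is embedded, contradicting our assumption. It is unlinked with its images under $\langle g\rangle$. If $h\notin\langle g\rangle$, then $ha$ lies in one of the three open arcs cut out by $a$, $z$ and $gz$. The pairs $\{ha,hz\}$ and $\{ha,hgz\}$ are unlinked with $\{a,z\}$ and $\{a,gz\}$, and $a\notin h\ell$. So $h\ell$ lies in the closure of that same arc, and is unlinked with $\ell$.

\smallskip
By Theorem~\ref{Thm:pair} and Zorn's lemma, there is a maximal lamination $\cL$. Call \emph{spirals} the leaves that are not axes. By Claim 2 and Lemma~\ref{Lem:isolated}, spirals are isolated in $\cL$, and the axes in $\cL$ form a closed discrete set. These axes cut the open disc into \emph{pieces}, which are the vertices of a simplicial tree with cyclic edge stabilizers. The spirals in a piece cut it into \emph{regions}, which are the vertices of a simplicial tree with trivial edge stabilizers. When a finitely generated group acts on a simplicial tree with finitely generated edge stabilizers, its vertex stabilizers are finitely generated. Applying this twice, we see that the stabilizer $G_\Delta$ of each region $\Delta$ is finitely generated.

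\begin{claim}
Each region is a triangle with trivial stabilizer.
\end{claim}

Let $V=\overline\Delta\cap S^1$, and call a pair in $V$ a \emph{diagonal} if it is not a side of $\Delta$. By maximality of $\cL$, no diagonal is embedded for $G_\Delta$.

Suppose that $G_\Delta$ is non-abelian. Its minimal set lies in $V$, and Theorem~\ref{Thm:pair} gives an embedded pair in its minimal model. Lift each point to the left endpoint of its fibre. The lifted pair is embedded for $G_\Delta$ and has points of $V$ on both sides, so it is a diagonal, a contradiction.

Suppose that $G_\Delta$ is abelian and contains $g\ne\id$. Then $G_\Delta$ fixes a point $a\in V$. For $z\in V$ not fixed by $g$, the pair $\{a,z\}$ separates $gz$ from $g^{-1}z$. It is thus a diagonal, and it is embedded for $G_\Delta$, again a contradiction. So $G_\Delta$ is trivial, there are no diagonals, and $\Delta$ is a triangle.

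\smallskip
No axis is a side of a triangle, since its stabilizer would preserve that triangle. So an axis is accumulated on each side by spirals, which share an endpoint with it by Lemma~\ref{Lem:isolated}. On a given side they all use the same endpoint, as otherwise two of them would have linked translates.

Cut the corners off each triangle, and glue the resulting hexagons equivariantly along the spirals. Each piece gives a simply connected surface with boundary. A boundary line is made of the corners at one point $a$ on one side of the axis of $a$, and $\Stab(a)$ acts on it by translations. By the previous paragraph, boundary lines correspond bijectively to sides of axes of $\cL$. Glue equivariantly the two lines associated with each axis. We obtain a simply connected surface on which $G$ acts freely and properly discontinuously.
\end{proof}

\subsection{The invariant measure}

\begin{prop}\label{Prop:tree}
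Let $G$ be finitely generated, non-abelian, weakly hyperbolic-like and minimal. If some embedded pair has no hyperbolic endpoint, then $G$ acts by isometries on an $\RR$-tree with trivial arc stabilizers and with a loxodromic element.
\end{prop}

\begin{proof}
By Lemma~\ref{Lem:isolated}, no leaf in the orbit closure of this pair has a hyperbolic endpoint. Let $\cL$ be a minimal lamination in this orbit closure. Its leaves have trivial stabilizers. If one leaf is isolated, then all are, and we take the dual simplicial tree. Assume from now on that no leaf is isolated.

For $\lambda,\lambda'\in\cL$, the \emph{interval} $[\lambda,\lambda']$ consists of $\lambda$, $\lambda'$ and the leaves separating them in the disc. It is compact and totally ordered. Its \emph{interior} $[\lambda,\lambda']\setminus\{\lambda,\lambda'\}$ is open in $\cL$. Call an interval \emph{thick} if its interior is non-empty. By minimality, the interior of a thick interval contains infinitely many translates of each leaf.

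No element $k$ sends an interval $J$ into its interior. Otherwise $k^2$ would preserve the order of $J$, and the iterates of an extremity under $k^2$ would converge monotonically to a leaf fixed by $k^2\ne\id$.

For a thick interval $J$ and any interval $I$, let $N_J(I)$ be the largest number of disjoint translates of $J$ contained in $I$. This number is finite. If not, a sequence of translates $g_nJ$ would shrink to a single leaf. Some $h$ moves that leaf into the interior of $J$, and then $hg_n$ sends $J$ into its interior for large $n$.

The function $N_J$ is $G$-invariant, and additive up to an error of $1$ when an interval is cut in two. Let $I_0$ be thick. Any interval $I$ is covered by finitely many translates of the interior of $I_0$. Hence
\begin{equation}\label{Eq:haar}
N_J(I)\le C\,(N_J(I_0)+1),
\end{equation}
where $C$ depends on $I$ and $I_0$ but not on $J$. Choose thick intervals $J_n$ shrinking to a leaf. Then $N_{J_n}(I_0)\to\infty$. Taking limits along a non-principal ultrafilter, define
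\[
d(\lambda,\lambda')=\lim_n\frac{N_{J_n}([\lambda,\lambda'])}{N_{J_n}(I_0)}.
\]
This function is finite by \eqref{Eq:haar}, invariant, and additive along intervals. It vanishes on intervals that are not thick. It is positive on thick ones, by \eqref{Eq:haar} with the roles of $I$ and $I_0$ exchanged.

It is also continuous along intervals. Indeed, suppose that $\lambda_n\to\lambda$ with $d(\lambda,\lambda_n)\ge c>0$. The infinitely many translates of $\lambda$ inside $I_0$ would give arbitrarily many disjoint subintervals of $I_0$, each of length at least $c$.

The three intervals joining three leaves overlap as in a tripod, because leaves are mutually unlinked. So $d$ is a pseudo-metric, intervals project onto geodesic segments of the metric quotient $T$, and $T$ is an $\RR$-tree. Distinct leaves are identified only if they bound a common complementary region, which concerns countably many leaves. Every non-degenerate arc of $T$ therefore contains the image of a leaf identified with no other. Its pointwise stabilizer fixes that leaf and is trivial.

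Finally, by Lemma~\ref{Lem:model}(2), some $g\in G$ sends a closed arc bounded by a leaf $\lambda$ into its interior. The leaves $g^n\lambda$ are nested, so $g$ is loxodromic, in both the simplicial and the non-simplicial case.
\end{proof}

\section{The classification}\label{Sec:end}

We use the structure theorem for actions on $\RR$-trees, due to Rips and Sela \cite{BF,GLP,Sel1}. We state the form proved by Guirardel for finitely generated groups \cite[Theorem 5.1]{Gui}, in the case of trivial arc stabilizers.

\begin{thm}\label{Thm:Rips}
Let a finitely generated group $G$ act minimally on an $\RR$-tree $T$ that is not a point, with trivial arc stabilizers. If $G$ does not split over the trivial group, then $T$ is a graph of actions in which each non-degenerate vertex tree $Y$ is of one of the following types:
\begin{itemize}
\item simplicial;
\item a line on which its stabilizer has dense orbits;
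\item dual to an arational measured foliation on a compact $2$-orbifold, whose fundamental group is the stabilizer of $Y$.
\end{itemize}
\end{thm}

Here the trees $Y$ cover $T$, and two of them share at most one point. The group $G$ acts minimally on a bipartite simplicial tree, the \emph{skeleton}. Its vertices are the trees $Y$ and the points $x$ lying in at least two of them, and its edges are the incidences $x\in Y$.

We also use standard properties of the first $\ell^2$-Betti number $\beta$; see \cite{Luc}. It is non-negative, and finite for finitely generated groups. It equals $-\chi(\Sigma)$ for a compact surface with $\chi(\Sigma)<0$. For infinite groups, $\beta(A*B)=\beta(A)+\beta(B)+1$. For a finite graph of groups with infinite cyclic edge groups, the Mayer--Vietoris sequence shows that $\beta$ is the sum of its values on the vertex groups.

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
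One implication is Corollary~\ref{Cor:glue}. For the other, let $G$ be finitely generated and hyperbolic-like. We argue by induction on $\lfloor\beta(G)\rfloor$.

If $G$ is abelian, it is free abelian. If it is a non-trivial free product, its factors are finitely generated and hyperbolic-like with $\beta\le\beta(G)-1$, and induction applies. If $G$ is a non-abelian surface group, it is not the Klein bottle group, whose maximal abelian subgroups are not all malnormal. So it is free or the group of a closed surface with $\chi<0$, and is a surface tower.

In the remaining case, Propositions~\ref{Prop:free} and~\ref{Prop:tree} give an action on an $\RR$-tree. Apply Theorem~\ref{Thm:Rips} to its minimal subtree. Since $G$ is freely indecomposable, no vertex tree is simplicial and no edge of the skeleton has trivial stabilizer. Since $G$ is torsion-free, the stabilizer of a vertex tree that is a line acts freely on it by translations. Such a line would have no incident edge in the skeleton, and $G$ would be abelian.

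So every vertex tree is dual to an arational foliation on an admissible surface. The stabilizer of an edge $(Y,x)$ is the full stabilizer of $x$ in the surface group, which is a boundary subgroup. Distinct edges at $Y$ correspond to distinct boundary subgroups. If a boundary component corresponds to no edge, attach to it a copy of $\ZZ$ by an isomorphism.

Thus $G$ is the fundamental group of a finite bipartite graph of groups, in which admissible surfaces are glued along all their boundary components to non-trivial subgroups $G_x$ of $G$. The groups $G_x$ are finitely generated, because $G$ and the edge groups are. They are hyperbolic-like, and $\beta(G_x)\le\beta(G)-1$ because there is at least one surface. By induction they are surface towers. Gluing the surfaces one at a time shows that $G$ is a surface tower.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:main}]
Surface towers are finitely presented by construction. A non-abelian one is a non-trivial free product or results from a gluing. In both cases $\beta\ge1$. In the second case, an essential non-peripheral two-sided simple closed curve on the surface gives a splitting over $\ZZ$. Finally, closed hyperbolic three-manifold groups are non-abelian and have $\beta=0$ \cite{Luc}.
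\end{proof}

\begin{thebibliography}{MS91}

\bibitem[BS]{BS} H. Baik and E. Samperton, \emph{Spaces of invariant circular orders of groups}, Groups Geom. Dyn. 12 (2018).

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. 121 (1995).

\bibitem[BCT]{BCT} C. Bonatti, J. Carnevale and M. Triestino, \emph{Non-locally discrete actions on the circle with at most $N$ fixed points}, Math. Z. (2024); arXiv:2306.11517.

\bibitem[CD]{CD} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).

\bibitem[Car1]{Car1} J. Carnevale, \emph{Groups acting on the line and the circle with at most $N$ fixed points}, Ph.D. thesis, 2022.

\bibitem[Car2]{Car2} J. Carnevale, \emph{Amalgamated free products of circle actions with a bounded number of fixed points}, arXiv:2604.23064.

\bibitem[CJ]{CJ} A. Casson and D. Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. 118 (1994).

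\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem[Ell]{Ell} R. Ellis, \emph{Lectures on topological dynamics}, Benjamin, 1969.

\bibitem[Fra1]{Fra1} S. Frankel, \emph{Quasigeodesic flows and M\"obius-like groups}, J. Differential Geom. 93 (2013).

\bibitem[Fra2]{Fra2} S. Frankel, \emph{Coarse hyperbolicity and closed orbits for quasigeodesic flows}, Ann. of Math. 188 (2018).

\bibitem[Gab]{Gab} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem[GLP]{GLP} D. Gaboriau, G. Levitt and F. Paulin, \emph{Pseudogroups of isometries of $\RR$ and Rips' theorem on free actions on $\RR$-trees}, Israel J. Math. 87 (1994).

\bibitem[Ghy]{Ghy} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001).

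\bibitem[Gui]{Gui} V. Guirardel, \emph{Actions of finitely generated groups on $\RR$-trees}, Ann. Inst. Fourier 58 (2008).

\bibitem[KT]{KT} K. Kim and M. Triestino, \emph{Ping-pong dynamics of hyperbolic-like actions with non-simple points}, arXiv:2506.01690.

\bibitem[Kov1]{Kov1} N. Kova\v{c}evi\'c, \emph{M\"obius-like groups of homeomorphisms of the circle}, Trans. Amer. Math. Soc. 351 (1999), 4791--4822.

\bibitem[Kov2]{Kov2} N. Kova\v{c}evi\'c, \emph{Examples of M\"obius-like groups which are not M\"obius groups}, Trans. Amer. Math. Soc. 351 (1999), 4823--4835.

\bibitem[Lev]{Lev} G. Levitt, \emph{Non-nesting actions on real trees}, Bull. London Math. Soc. 30 (1998).

\bibitem[L\"uc]{Luc} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MO]{MO} A. Minasyan and D. Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015).

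\bibitem[MS84]{MS84} J. Morgan and P. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).

\bibitem[MS91]{MS91} J. Morgan and P. Shalen, \emph{Free actions of surface groups on $\RR$-trees}, Topology 30 (1991).

\bibitem[Pen]{Pen} R. Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988).

\bibitem[Sac]{Sac} R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).

\bibitem[Sch]{Sch} M. Scharlemann, \emph{The complex of curves on non-orientable surfaces}, J. London Math. Soc. 25 (1982).

\bibitem[Sel1]{Sel1} Z. Sela, \emph{Acylindrical accessibility for groups}, Invent. Math. 129 (1997).

\bibitem[Sel2]{Sel2} Z. Sela, \emph{Diophantine geometry over groups I: Makanin--Razborov diagrams}, Publ. Math. IH\'ES 93 (2001).

\bibitem[Tuk]{Tuk} P. Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. 391 (1988).

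\end{thebibliography}

\end{document}
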